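\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\newcommand{\I}{\mathbb{I}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title[Compressible Euler equations]{On the breakdown of classical solutions of the compressible Euler equations: compression or vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the isentropic compressible Euler equations in two and three dimensions, for smooth data of any size with positive density. For every adiabatic index $\gamma>1$, we prove that a classical solution can break down in finite time only if the density loses its positive lower bound, or the \emph{negative part} of the smallest eigenvalue of the deformation tensor fails to belong to $L^1_tL^\infty_x$. Thus, away from vacuum, Oleinik's one-sided Lipschitz condition on the velocity propagates full regularity. No symmetry is imposed, and no bound is assumed on the rate of expansion, the vorticity or the density gradient. For a general barotropic pressure law we also prove a Beale--Kato--Majda criterion that involves only the divergence and the curl of the velocity. For planar flows, irrotational flows and axisymmetric flows without swirl, the divergence alone controls the breakdown. Both results remove the density gradient from the classical continuation principle.
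\end{abstract}

\keywords{Compressible Euler equations, classical solutions, blow-up criterion, deformation tensor, one-sided Lipschitz condition.}

\maketitle

\section{Introduction}

The Euler equations describe a gas in which viscosity and heat conduction can be neglected. In such a gas compression waves steepen and rarefaction waves spread out, so one expects singularities to be caused by compression. In $\R^d$ with $d=2$ or $3$, the isentropic equations read
\begin{equation}\label{euler}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\[4pt]
(\rho u)_t+\dv(\rho u\otimes u)+\nabla P=0.
\end{cases}
\end{equation}
Here $\rho$ is the density, $u$ is the velocity, and the pressure $P=P(\rho)$ satisfies
\begin{equation}\label{general}
P\in C^\infty(0,\infty),\qquad P'>0.
\end{equation}
The main example is the polytropic law
\begin{equation}\label{poly}
P=A\rho^\gamma,\qquad A>0,\quad \gamma>1.
\end{equation}
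We fix a constant $\overline\rho>0$ and an integer $s\geq3$, and prescribe
\begin{equation}\label{data}
(\rho,u)|_{t=0}=(\rho_0,u_0),\qquad (\rho_0-\overline\rho,u_0)\in H^s(\R^d),\qquad \inf\rho_0>0.
\end{equation}

We write $|f|_p=\|f\|_{L^p(\R^d)}$, $\|f\|_k=\|f\|_{H^k(\R^d)}$ and $\int f=\int_{\R^d}f\dd x$. Repeated indices are summed, $\partial_{ij}=\partial_i\partial_j$, and $\mathbb{A}:\mathbb{B}=a_{ij}b_{ij}$. The Euclidean norm of a tensor is $|\cdot|$, and $\I$ is the unit matrix. The deformation tensor, the vorticity and the \emph{maximal rate of compression} are
\begin{equation}\label{defa}
\begin{gathered}
D(u)=\frac{\nabla u+(\nabla u)^\top}{2},\qquad \omega=\rot u,\\
a(t)=\sup_{x\in\R^d}\max\big\{0,-\lambda_{\min}\big(D(u)(t,x)\big)\big\},
\end{gathered}
\end{equation}
where $\lambda_{\min}$ is the smallest eigenvalue. Equivalently, $a(t)$ is the least nonnegative constant in the one-sided Lipschitz condition
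$$
\big(u(t,x)-u(t,y)\big)\cdot(x-y)\geq -a(t)|x-y|^2,\qquad x,y\in\R^d .
$$

The local theory and the standard continuation principle are due to Kato and Majda; see also \cite[Chapter 4]{BCD}.

\begin{theorem}\cite{Kato,Majda}\label{local}
Assume \eqref{general} and \eqref{data}. Then \eqref{euler} has a unique maximal classical solution
$$
(\rho-\overline\rho,u)\in C([0,\overline T);H^s)\cap C^1([0,\overline T);H^{s-1}),\qquad \rho>0 .
$$
If $\overline T<\infty$, then either the values of $\rho$ are contained in no compact subset of $(0,\infty)$, or
\begin{equation}\label{majda}
\int_0^{\overline T}\big(|\nabla u|_\infty+|\nabla\rho|_\infty\big)\dd t=\infty .
\end{equation}
Moreover, if $T<\overline T$ and a sequence of data converges to $(\rho_0,u_0)$ in $H^s$, then the corresponding solutions eventually exist on $[0,T]$ and converge in $C([0,T];H^s)$.
\end{theorem}

Breakdown does occur \cite{Sideris}. The known examples include shocks \cite{BSV,CM,LS} and implosions \cite{CCSV,MRRS}. However, \eqref{majda} says little about the mechanism, since it treats all first derivatives alike.

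For neighbouring models much more is known. For the incompressible Euler equations, Beale--Kato--Majda \cite{BKM} showed that $\int|\omega|_\infty\dd t$ controls the breakdown, and Ponce \cite{Ponce} showed the same for $\int|D(u)|_\infty\dd t$. Ponce's criterion was extended to the compressible Navier--Stokes equations by Huang--Li--Xin \cite{HLX}, and to viscous compressible MHD without resistivity by Zhu \cite{Zhu}; see \cite{SWZ,XZ} for other viscous criteria. In the compressible results the density gradient is estimated through the ellipticity of the viscous stress, which is not available for \eqref{euler}.

For \eqref{euler} itself, the refinements of \eqref{majda} known to us, such as that of Chemin \cite{Chemin}, still contain the gradient of a thermodynamic variable. The vorticity alone does not control the breakdown, even when it blows up \cite[Remark 1.3]{CCSV}. The role of compression is well understood in one dimension, by means of Riemann invariants \cite{CPZ,Lax}. In several dimensions, the good effect of expansion has been used near particular flows, see for instance \cite{EK,Grassin}. The condition $a\in L^1$, which goes back to Oleinik \cite{Oleinik}, is known to give $L^2$ stability and uniqueness by the relative entropy method \cite{Dafermos,FGJ}.

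This leaves two questions which, as far as we know, have been open for $d\geq2$. Does the velocity alone control the breakdown of an inviscid gas? If so, can a singularity form while the compression stays bounded? Our main result answers the second question, away from vacuum.

\begin{theorem}[\textbf{One-sided blow-up criterion}]\label{main1}
Let $d\in\{2,3\}$, assume \eqref{poly} and \eqref{data}, and let $(\rho,u)$ be the solution given by Theorem \ref{local}. If $\overline T<\infty$, then
\begin{equation}\label{crit1}
\int_0^{\overline T}a(t)\dd t=\infty\qquad\text{or}\qquad \inf_{[0,\overline T)\times\R^d}\rho=0 .
\end{equation}
\end{theorem}

The next result answers the first question, for every pressure law and with no alternative concerning the density.

\begin{theorem}[\textbf{Beale--Kato--Majda criterion}]\label{main2}
Let $d\in\{2,3\}$, assume \eqref{general} and \eqref{data}, and let $(\rho,u)$ be the solution given by Theorem \ref{local}. If $\overline T<\infty$, then
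\begin{equation}\label{crit2}
\int_0^{\overline T}\big(|\dv u|_\infty+\|\omega\|_{BMO}\big)\dd t=\infty .
\end{equation}
If the values of $\rho$ stay in a compact subset of $(0,\infty)$, then $|\dv u|_\infty$ can be replaced by $\|\dv u\|_{BMO}$ in \eqref{crit2}.
\end{theorem}

\begin{corollary}\label{cor}
In the setting of Theorem \ref{main2}, let $\overline T<\infty$. Then Ponce's criterion $\int_0^{\overline T}|D(u)|_\infty\dd t=\infty$ holds. Moreover,
\begin{equation}\label{crit3}
\int_0^{\overline T}|\dv u|_\infty\dd t=\infty
\end{equation}
in each of the following cases: {\rm(i)} $d=2$; {\rm(ii)} $d=3$ and $\rot u_0=0$; {\rm(iii)} $d=3$, $s\geq4$, and the data are axisymmetric without swirl.
\end{corollary}

\begin{remark}
For an incompressible fluid $D(u)$ is trace free, so a lower bound on it is also an upper bound. For a gas this is not so, and $a\in L^1$ gives no direct control of $\int|\nabla u|_\infty\dd t$. The time exponent in \eqref{crit1} cannot be lowered, because the shocks of \cite{BSV} form at positive density with $|\nabla u|_\infty\leq C(\overline T-t)^{-1}$. We do not decide whether the second alternative in \eqref{crit1} can occur without the first, and we do not treat variable entropy.
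\end{remark}

\begin{remark}
Our starting point is the key observation of \cite[Section 4.1]{Zhu}, which has its roots in \cite{HLX,Ponce}. In the estimates for a frozen-in field and for its gradient, $\nabla u$ is paired with a symmetric matrix, so that only $D(u)$ appears. We apply this to the whole system \eqref{euler}, sound waves included, and keep track of signs. We construct energies at the levels $H^2$ and $H^3$ whose time derivatives equal $-\int D(u):\Sigma$, up to admissible errors, with $\Sigma$ pointwise \emph{positive semidefinite} under \eqref{poly}. The central step is the identity \eqref{sos}.

We also borrow three general techniques: the search for sums of squares among integrations by parts \cite{JM}, cubic corrections of an energy \cite{HITW}, and an inequality of Lions--Villani for nonnegative functions \cite{LV}.
\end{remark}

The paper has three further sections. Section 2 collects some inequalities and algebraic facts. Section 3 contains the a priori estimates: for the density and the vorticity in Section 3.1, for the $H^2$ norm in Section 3.2, and for the $H^3$ norm in Section 3.3. The blow-up criteria are deduced in Section 4.

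\section{Preliminary}

From now on a planar flow is regarded as a three-dimensional flow with $u_3=0$ that does not depend on $x_3$. This does not change $a(t)$. All indices then run from $1$ to $3$ and all matrices are $3\times3$, while integrals are still taken over $\R^d$.

We begin with the Gagliardo--Nirenberg inequalities, in a form valid for both $d=2$ and $d=3$.

\begin{lemma}\label{GN}
For $f\in H^2(\R^d)$ we have
\begin{align}
|f|_p&\leq C|f|_2^{\frac3p-\frac12}\|f\|_1^{\frac32-\frac3p}\qquad(2\leq p\leq6),\notag\\
|f|_p&\leq C\|f\|_1^{\frac12+\frac3p}\|f\|_2^{\frac12-\frac3p}\qquad(6\leq p\leq\infty),\notag\\
|\nabla f|_4^2&\leq C|f|_\infty|\nabla^2f|_2.\label{GN4}
\end{align}
\end{lemma}

The next lemma is the logarithmic inequality of Kozono--Taniuchi, applied to $\nabla u$ and combined with the boundedness of the Riesz transforms on $BMO$.

\begin{lemma}\cite{KT}\label{loglemma}
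For a vector field $u\in H^3(\R^d)$,
$$
|\nabla u|_\infty\leq C+C\big(\|\dv u\|_{BMO}+\|\rot u\|_{BMO}\big)\log(e+\|u\|_3).
$$
\end{lemma}

A one-sided bound improves the integrability of $\nabla^2u$. This is a matrix form of the inequality in \cite{LV}. We write $H^\infty=\bigcap_kH^k$.

\begin{lemma}\label{LVlemma}
Let $u\in H^\infty(\R^d)$, and let $a\geq0$ be a constant with $D(u)+a\I\geq0$. Put $\Theta=\dv u+3a\geq0$. Then, with an absolute constant $C$,
$$
\int\frac{|\nabla^2u|^4}{(1+\Theta)^2}\leq C|\nabla^3u|_2^2 .
$$
\end{lemma}
\begin{proof}
For a unit vector $e$, let $f=e\cdot(D(u)+a\I)e$, so that $0\leq f\leq\Theta$. An integration by parts gives
$$
\int\frac{|\nabla f|^4}{(1+f)^2}=\int\frac{\dv(|\nabla f|^2\nabla f)}{1+f}\leq C\Big(\int\frac{|\nabla f|^4}{(1+f)^2}\Big)^{\frac12}|\nabla^2f|_2 .
$$
Hence $\int|\nabla f|^4(1+\Theta)^{-2}\leq C|\nabla^3u|_2^2$. Taking $e=e_i$ and $e=(e_i+e_j)/\sqrt2$ with $i\neq j$, we get the same bound for each entry $D_{ij}$ of $D(u)$ in place of $f$. It remains to use $\partial_{ij}u_k=\partial_iD_{jk}+\partial_jD_{ik}-\partial_kD_{ij}$.
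\end{proof}

Finally we need some algebra. We denote the cofactor matrix by $\cof$, and recall Piola's identity $\dv\cof\nabla^2f=0$.

\begin{lemma}\label{algebra}
Let $B$ be a symmetric $3\times3$ matrix, let $g\in\R^3$ and $z\in\R$, and let $W$ be a totally symmetric $3$-tensor on $\R^3$. Then
\begin{itemize}
\item[(i)] $|B|^2\I-B^2\geq0$ and $|B|^2\I-B^2\geq2\cof B$;
\item[(ii)] $\cof(B+z\,g\otimes g)-\cof B$ equals
$$
z\big[Bg\otimes g+g\otimes Bg-|g|^2B-(\tr B)\,g\otimes g+(|g|^2\tr B-g\cdot Bg)\I\big];
$$
\item[(iii)] the matrix $\big(2|W|^2\delta_{pq}+3W_{pii}W_{qjj}-3W_{pij}W_{qij}\big)_{p,q}$ is positive semidefinite.
\end{itemize}
\end{lemma}
\begin{proof}
If $B$ is diagonal with entries $\lambda_i$, then (i) reduces to $\lambda_i^2+\lambda_j^2\geq\max\{0,2\lambda_i\lambda_j\}$. Part (ii) follows by expanding the formula
$$
\cof B=B^2-(\tr B)B+\tfrac12\big((\tr B)^2-|B|^2\big)\I .
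$$

By rotation invariance, it suffices to check the $(1,1)$ entry in (iii). Put
$$
\xi=W_{111},\quad \eta=W_{122}+W_{133},\quad \mu=\sum_{i\geq2}W_{11i}^2,\quad \nu=\sum_{i,j\geq2}W_{1ij}^2\geq\frac{\eta^2}{2}.
$$
Then $|W|^2\geq\xi^2+3\mu+3\nu$ and $W_{1ij}W_{1ij}=\xi^2+2\mu+\nu$. So the entry is at least
$$
-\xi^2+\tfrac32\eta^2+3(\xi+\eta)^2=\tfrac12(2\xi+3\eta)^2\geq0 .
$$
\end{proof}

\section{A priori estimates}

In this section $P$ satisfies \eqref{general}, and $(\rho,u)$ is a solution on $[0,T]$ such that
\begin{equation}\label{standing}
(\rho-\overline\rho,u)\in C^1([0,T];H^\infty),\qquad K^{-1}\leq\rho\leq K .
\end{equation}
The letter $C$ denotes constants that depend only on $P$, $\overline\rho$, $K$ and an upper bound for $\|(\rho_0-\overline\rho,u_0)\|_3$. They do not depend on $T$. We say so explicitly whenever \eqref{poly} is used.

Let $D_t=\partial_t+u\cdot\nabla$ and
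\begin{gather*}
\ell=\log(\rho/\overline\rho),\qquad G=\nabla\ell,\qquad L=\nabla^2\ell,\qquad r=|G|^2,\\
S=D(u),\qquad \theta=\dv u,\qquad \Omega_{ij}=\partial_iu_j-\partial_ju_i .
\end{gather*}
We regard $c^2=\mathrm{d}P/\mathrm{d}\rho$ as a function of $\ell$, and a prime on a function of $\ell$ denotes its derivative. Define the enthalpy $h$ and the functions $\kappa$, $m$, $w$ by
$$
h'=c^2,\qquad \kappa=(\log c^2)',\qquad m=1+3\kappa,\qquad w=\rho c^6 .
$$
Then $\nabla w=mwG$. Under \eqref{poly}, $\kappa=\gamma-1$ is a positive constant. System \eqref{euler} becomes
\begin{equation}\label{sys}
D_t\ell=-\theta,\qquad D_tu=-\nabla h=-c^2G .
\end{equation}
We will often use $D_tc^2=-\kappa c^2\theta$ and $\frac{d}{dt}\int\rho f=\int\rho D_tf$.

We further set
$$
b(t)=|\omega|_\infty,\qquad \Theta=\theta+3a(t),\qquad X=1+\|(\ell,u)\|_2,\qquad Y=1+\|(\ell,u)\|_3,
$$
and
$$
\Lambda_1(t)=\int_0^t(1+a+b)\dd\tau,\qquad \Lambda_2(t)=\int_0^t(1+|\nabla u|_\infty)\dd\tau .
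$$
The matrix $S+a\I$ is positive semidefinite with trace $\Theta$. Hence, pointwise,
\begin{equation}\label{pointwise}
|\nabla u|\leq C(\Theta+a+b),
\end{equation}
and for every symmetric matrix $B$ and every $\mu\geq0$,
\begin{equation}\label{onesided}
B\geq\mu\I\quad\Longrightarrow\quad S:B\geq\mu\Theta-a\tr B .
\end{equation}

\subsection{The density and the vorticity}\ \\

The vorticity obeys the same equation as the magnetic field in \cite{Zhu}, and the argument given there needs only the lower bound on $S$.

\begin{lemma}[\textbf{Estimates for $\rho$ and $\omega$}]\label{basic}
For $0\leq t\leq T$,
\begin{equation}\label{rhoomega}
|\rho(t)|_\infty\leq|\rho_0|_\infty\exp\Big(3\int_0^ta\dd\tau\Big),\qquad b(t)\leq b(0)\exp\Big(2\int_0^ta\dd\tau\Big),
\end{equation}
and
\begin{equation}\label{low}
|(\ell,u)|_2\leq C,\qquad |G|_2+|\nabla u|_2\leq CX^{\frac12},\qquad |G|_4^2\leq CX .
\end{equation}
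\end{lemma}
\begin{proof}
We have $D_t\ell=-\theta\leq3a$. Since $D_t\omega=(\omega\cdot\nabla)u-\theta\omega$,
$$
\tfrac12D_t|\omega|^2=\omega\cdot(S-\theta\I)\omega\leq2a|\omega|^2,
$$
because each eigenvalue of $S-\theta\I$ is minus the sum of two eigenvalues of $S$. Integration along particle paths gives \eqref{rhoomega}.

Let $\Pi(\rho)$ vanish to second order at $\overline\rho$ and satisfy $\mathrm{d}^2\Pi/\mathrm{d}\rho^2=c^2/\rho$. The energy $\int(\frac12\rho|u|^2+\Pi(\rho))$ is conserved, and by \eqref{standing} it is comparable to $|(\ell,u)|_2^2$. This is the first bound in \eqref{low}. The second follows by interpolation, and the third from \eqref{GN4} and $|\ell|_\infty\leq C$.
\end{proof}

\subsection{Lower order estimate}\ \\

We start from the energy
$$
E_2=\frac12\int\big(\rho c^4|\nabla^2u|^2+w|L|^2\big).
$$
The weights are chosen so that the terms of the form $G\,L\,\nabla^2u$ cancel, except for one that contains the vorticity.

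\begin{lemma}[\textbf{Second order identity}]\label{id2}
We have
\begin{equation}\label{E2}
\begin{split}
\frac{dE_2}{dt}=&-\int\rho c^4\,S:\Gamma_2-\int w\,S:\Big(\frac{3\kappa}{2}|L|^2\I+2L^2\Big)\\
&+\int S_{jk}\,\partial_i\big((\kappa^2+\kappa')wG_iG_jG_k\big)+V,
\end{split}
\end{equation}
where
\begin{gather*}
(\Gamma_2)_{pq}=\kappa|\nabla^2u|^2\delta_{pq}+2\,\partial_{pj}u\cdot\partial_{qj}u+\partial_{ij}u_p\,\partial_{ij}u_q,\\
V=2\int\kappa w\,L_{ij}G_k\,\partial_i\Omega_{jk}.
\end{gather*}
\end{lemma}
\begin{proof}
Differentiating \eqref{sys} twice, we find
\begin{align*}
D_t\partial_{ij}u_k&=-\partial_{ijk}h-\partial_iu_l\,\partial_{lj}u_k-\partial_ju_l\,\partial_{li}u_k-\partial_{ij}u_l\,\partial_lu_k,\\
D_tL_{ij}&=-\partial_{ij}\theta-\partial_iu_l\,L_{lj}-\partial_ju_l\,L_{li}-G_k\,\partial_{ij}u_k .
\end{align*}
When these are multiplied by $\partial_{ij}u_k$ and $L_{ij}$, each factor $\nabla u$ is paired with a symmetric matrix and can be replaced by $S$. Together with the derivatives of the weights, these terms give the first two integrals in \eqref{E2}. What remains is
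$$
I_0=-\int\rho c^4\,\partial_{ij}u_k\,\partial_{ijk}h-\int wL_{ij}\big(\partial_{ij}\theta+G_k\partial_{ij}u_k\big).
$$
We integrate the first term by parts in $x_k$. Since $\nabla(\rho c^4)=(1+2\kappa)\rho c^4G$ and $\nabla^2h=c^2(L+\kappa G\otimes G)$, this gives
$$
I_0=\int w\big[2\kappa L_{ij}G_k\partial_{ij}u_k+\kappa G_iG_j\partial_{ij}\theta+\kappa(1+2\kappa)G_iG_jG_k\partial_{ij}u_k\big].
$$
Writing $\theta=\partial_ku_k$ and integrating by parts in $x_k$ once more,
$$
\int\kappa wG_iG_j\partial_{ij}\theta=-\int w\big[(\kappa m+\kappa')G_iG_jG_k\partial_{ij}u_k+2\kappa L_{ij}G_k\partial_{ik}u_j\big].
$$
Therefore $I_0=V-\int(\kappa^2+\kappa')wG_iG_jG_k\partial_{ij}u_k$. A last integration by parts, in $x_i$, yields \eqref{E2}.
\end{proof}

The term $V$ is a time derivative, up to errors that contain the undifferentiated vorticity.

\begin{lemma}[\textbf{The vorticity term}]\label{vort}
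Let $N_2=2\int\kappa\rho c^4\,\Omega_{jk}G_k\,\partial_j\theta$. Then
$$
|N_2|\leq CbX^{\frac32},\qquad \Big|V-\frac{dN_2}{dt}\Big|\leq CbX^2+Cb\int|\nabla u||G||\nabla^2u| .
$$
\end{lemma}
\begin{proof}
The first bound follows from \eqref{low}, which also gives $\int(|L|^2+r^2)\leq CX^2$. Hence an integration by parts in $x_i$ shows that
$$
V=-2\int\kappa w\,\Omega_{jk}G_k\,\partial_j\Delta\ell+O(bX^2).
$$
On the other hand,
\begin{gather*}
D_t(\kappa c^4\Omega)=O(|\nabla u||\omega|),\qquad D_tG_k=-\partial_k\theta+O(|\nabla u||G|),\\
D_t\partial_j\theta=-c^2\partial_j\Delta\ell+O\big(|G||L|+|G|^3+|\nabla u||\nabla^2u|\big).
\end{gather*}
Since $\Omega_{jk}\partial_k\theta\,\partial_j\theta=0$, we obtain
$$
\frac{dN_2}{dt}=-2\int\kappa w\,\Omega_{jk}G_k\,\partial_j\Delta\ell+O\Big(bX^2+b\int|\nabla u||G||\nabla^2u|\Big),
$$
and the lemma follows.
\end{proof}

The matrix paired with $S$ in \eqref{E2} is indefinite. For a polytropic gas this is repaired by \emph{subtracting} a quartic term from the energy, and the result is still coercive.

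\begin{lemma}[\textbf{A sum of squares}]\label{key}
Assume \eqref{poly}, and put
$$
\beta=\frac{\kappa(3\kappa+2)}{2},\qquad \mathcal E=E_2-\frac\beta4\int wr^2,\qquad M=L+\kappa\,G\otimes G .
$$
Then
\begin{equation}\label{coercive}
\mathcal E\geq\frac12\int\rho c^4|\nabla^2u|^2+\frac1{24}\int w|L|^2,
\end{equation}
and
\begin{equation}\label{calE}
\frac{d\mathcal E}{dt}+\int\rho c^4\,S:\Gamma_2+\int w\,S:\Sigma_2=V-(\beta-\kappa^2)\int w\,\Omega_{ij}G_i(LG)_j,
\end{equation}
where
\begin{equation}\label{sos}
\Sigma_2=\frac{3\kappa}{2}\big(|M|^2\I-M^2\big)-\frac{2\kappa^2}{\gamma}\cof M+M^2+\Big(1+\frac{3\kappa}{2}\Big)\Big(L+\frac{\kappa}{2}r\I\Big)^2\geq0 .
\end{equation}
\end{lemma}
\begin{proof}
Let $U=wrG$ and $J=LG\otimes G+G\otimes LG$. Then
$$
\partial_jU_i=w\big(mrG_iG_j+2G_i(LG)_j+rL_{ij}\big).
$$
So the symmetric part of $\nabla U$ is $w\Xi$, with
$$
\Xi=mr\,G\otimes G+J+rL,\qquad \tr\Xi=mr^2+2G\cdot LG+r\Delta\ell .
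$$

\underline{Step 1}: Coercivity. Since $\int\dv U=0$ and $|r\I+2G\otimes G|=\sqrt{11}\,r$,
$$
m\int wr^2=-\int w\,L:(r\I+2G\otimes G)\leq\sqrt{11}\int wr|L| .
$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{hardy}
\int wr^2\leq\frac{11}{m^2}\int w|L|^2 .
\end{equation}
As $\beta=(m^2-1)/6$, we get $\frac\beta4\int wr^2\leq\frac{11}{24}\int w|L|^2$. This proves \eqref{coercive}.

\underline{Step 2}: The time derivative. From $D_tG_i=-\partial_i\theta-\partial_iu_j\,G_j$ we obtain
\begin{equation}\label{quartic}
-\frac{d}{dt}\,\frac\beta4\int wr^2=\beta\int w\,S:\Big(\frac{3\kappa}{4}r^2\I+r\,G\otimes G\Big)+\beta\int U\cdot\nabla\theta .
\end{equation}
The last integral is $\int U_i\partial_{ij}u_j$. It can be integrated by parts in $x_i$ or in $x_j$, which gives
\begin{align*}
\int U\cdot\nabla\theta&=-\int w\,S:(\tr\Xi)\I,\\
\int U\cdot\nabla\theta&=-\int w\,S:\Xi-\int w\,\Omega_{ij}G_i(LG)_j .
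\end{align*}
In \eqref{quartic} we use the first formula with weight $\kappa^2$ and the second with weight $\beta-\kappa^2$.

Next, $\nabla^2\sqrt w=\frac m2\sqrt w\,(L+\frac m2G\otimes G)$. By Piola's identity,
\begin{equation}\label{piola}
\int w\,S:\cof\Big(L+\frac m2G\otimes G\Big)=0 .
\end{equation}
Finally, $\kappa'=0$ and $\partial_i(wG_iG_jG_k)=w\big((mr+\Delta\ell)G\otimes G+J\big)_{jk}$. Adding \eqref{E2}, \eqref{quartic} and a multiple of \eqref{piola}, we arrive at \eqref{calE} with
\begin{equation}\label{raw}
\begin{split}
\Sigma_2={}&\frac{3\kappa}{2}|L|^2\I+2L^2-\kappa^2\big((mr+\Delta\ell)G\otimes G+J\big)-\beta\Big(\frac{3\kappa}{4}r^2\I+r\,G\otimes G\Big)\\
&+\kappa^2(\tr\Xi)\I+(\beta-\kappa^2)\Xi-\frac{2\kappa^2}{\gamma}\cof\Big(L+\frac m2G\otimes G\Big).
\end{split}
\end{equation}

\underline{Step 3}: The matrices \eqref{raw} and \eqref{sos} agree. We apply Lemma \ref{algebra}(ii) with $B=L$ and $g=G$, once for $z=m/2$ and once for $z=\kappa$. Since $\frac m2-\kappa=\frac\gamma2$,
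$$
\cof\Big(L+\frac m2G\otimes G\Big)=\cof M+\frac\gamma2\big[J-rL-\Delta\ell\,G\otimes G+(r\Delta\ell-G\cdot LG)\I\big].
$$
When this is inserted in \eqref{raw}, the terms containing $\Delta\ell$ cancel, and we are left with
\begin{equation}\label{expanded}
\begin{split}
\Sigma_2+\frac{2\kappa^2}{\gamma}\cof M={}&\Big[\frac{3\kappa}{2}|L|^2+3\kappa^2\,G\cdot LG+\Big(\frac{\kappa^2}{4}+\frac{15\kappa^3}{8}\Big)r^2\Big]\I\\
&+2L^2+\Big(1-\frac{3\kappa}{2}\Big)\big(\kappa J+\kappa^2r\,G\otimes G\big)+\beta rL .
\end{split}
\end{equation}
Now
\begin{gather*}
M^2=L^2+\kappa J+\kappa^2r\,G\otimes G,\qquad |M|^2=|L|^2+2\kappa\,G\cdot LG+\kappa^2r^2,\\
\Big(L+\frac\kappa2r\I\Big)^2=L^2+\kappa rL+\frac{\kappa^2}{4}r^2\I .
\end{gather*}
So the right side of \eqref{expanded} equals
$$
\frac{3\kappa}{2}|M|^2\I+\Big(1-\frac{3\kappa}{2}\Big)M^2+\Big(1+\frac{3\kappa}{2}\Big)\Big(L+\frac\kappa2r\I\Big)^2,
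$$
which gives the formula in \eqref{sos}.

By Lemma \ref{algebra}(i) and $\kappa<\gamma$, the sum of the first two terms in \eqref{sos} is at least
$$
\Big(\frac{3\kappa}{2}-\frac{\kappa^2}{\gamma}\Big)\big(|M|^2\I-M^2\big)\geq0 .
$$
The other two terms are positive multiples of squares of symmetric matrices. Hence $\Sigma_2\geq0$.
\end{proof}

\begin{remark}
For an irrotational flow the right side of \eqref{calE} vanishes. Then \eqref{onesided}, \eqref{coercive} and \eqref{hardy} give $\frac{d}{dt}\mathcal E\leq C_\gamma\,a(t)\,\mathcal E$, where $C_\gamma$ depends only on $\gamma$ and not on any bound for the density.
\end{remark}

\begin{lemma}[\textbf{Lower order estimate}]\label{H2}
For $0\leq t\leq T$ we have $X(t)\leq Ce^{C\Lambda_2(t)}$. If \eqref{poly} holds, then also $X(t)\leq Ce^{C\Lambda_1(t)}$.
\end{lemma}
\begin{proof}
For the first claim let $F=E_2-N_2$ and $\Lambda=\Lambda_2$. For the second let $F=\mathcal E-N_2$ and $\Lambda=\Lambda_1$. By Lemma \ref{vort}, $|N_2|\leq\epsilon X^2+C_\epsilon b^4$. With \eqref{low} and \eqref{coercive}, this gives in both cases
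\begin{equation}\label{F1}
X^2\leq CF+C(1+b^4),\qquad F(0)\leq C .
\end{equation}
We claim that in both cases
\begin{equation}\label{F2}
\frac{dF}{dt}\leq C\,\frac{d\Lambda}{dt}\,(X^2+b^8).
\end{equation}

In the first case, \eqref{low} shows that the three integrals containing $S$ in \eqref{E2} are $O(|\nabla u|_\infty X^2)$. Moreover $b\leq C|\nabla u|_\infty$ and
$$
b\int|\nabla u||G||\nabla^2u|\leq C|\nabla u|_\infty\,bX^{\frac32}\leq C|\nabla u|_\infty(X^2+b^4).
$$
So \eqref{F2} follows from Lemmas \ref{id2} and \ref{vort}.

In the second case we apply \eqref{onesided} to $\Gamma_2\geq\kappa|\nabla^2u|^2\I$ and to $\Sigma_2\geq0$. Their traces are $O(|\nabla^2u|^2+|L|^2+r^2)$, and the last integral in \eqref{calE} is $O(bX^2)$. Thus
$$
\frac{dF}{dt}+\kappa\int\rho c^4\,\Theta|\nabla^2u|^2\leq C(a+b)X^2+Cb\int|\nabla u||G||\nabla^2u| .
$$
By Young's inequality, \eqref{pointwise} and \eqref{low}, for $0<\epsilon\leq1$,
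\begin{align*}
b\int|\nabla u||G||\nabla^2u|&\leq\epsilon\int|\nabla u||\nabla^2u|^2+C_\epsilon b^2|\nabla u|_2|G|_4^2\\
&\leq C\epsilon\int\Theta|\nabla^2u|^2+C(a+b)X^2+C_\epsilon b^2X^{\frac32}.
\end{align*}
For small $\epsilon$ the first term is absorbed. Since $b^2X^{3/2}\leq X^2+b^8$, we obtain \eqref{F2}.

By \eqref{rhoomega}, $b\leq Ce^{2\Lambda}$ in both cases. Hence \eqref{F1} and \eqref{F2} give
$$
X^2(t)\leq Ce^{16\Lambda(t)}+C\int_0^t\frac{d\Lambda}{d\tau}X^2\dd\tau,
$$
and Gronwall's inequality completes the proof.
\end{proof}

\subsection{Improved regularity}\ \\

The $H^2$ norm does not control $|\nabla\rho|_\infty$, so we need one more derivative. Thanks to Lemma \ref{H2}, only the cubic terms require an exact treatment at this level.

The symbol $\langle\nabla^{k_1}v_1,\dots,\nabla^{k_n}v_n\rangle$ stands for any finite sum of integrals
$$
\int f(\ell)\,\phi_1\cdots\phi_n,
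$$
where $\phi_i$ is a component of $\nabla^{k_i}v_i$, and $f$ is a smooth function that depends only on $P$ and $\overline\rho$. We use three classes of finite sums of such terms, always with $v_i\in\{\ell,u\}$:
\begin{itemize}
\item[$\mathcal N$:] terms $\langle\nabla^2v_1,\nabla^2v_2,\nabla^2v_3\rangle$ and $\langle\nabla v_1,\nabla^2v_2,\nabla^3v_3\rangle$;
\item[$\mathcal Q$:] terms $\langle\nabla\Omega,\nabla^2u,\nabla^3u\rangle$;
\item[$\mathcal R$:] terms $\langle\nabla^{k_1}v_1,\dots,\nabla^{k_n}v_n\rangle$ with $n\geq4$, $1\leq k_i\leq3$, $\sum k_i=7$, and $v_i=u$ for at least one $i$.
\end{itemize}
For two functions of time we write $I\approx I'$ if
$$
I-I'=\frac{dN}{dt}+Q+R\qquad\text{with }N\in\mathcal N,\ Q\in\mathcal Q,\ R\in\mathcal R .
$$

\begin{lemma}[\textbf{Estimates for the error terms}]\label{errors}
Let $N\in\mathcal N$, $Q\in\mathcal Q$, $R\in\mathcal R$ and $\epsilon>0$. Then $|N|\leq CX^{3/2}Y^{3/2}$, and
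\begin{align}
|Q|+|R|&\leq\epsilon\int\Theta|\nabla^3u|^2+C_\epsilon(b+X^2)Y^2+CX^{14},\label{err1}\\
|Q|+|R|&\leq C(1+|\nabla u|_\infty)(Y^2+X^{14}).\label{err2}
\end{align}
\end{lemma}
\begin{proof}
Let $v=(\ell,u)$. Lemma \ref{GN} gives
\begin{gather*}
|\nabla v|_6\leq CX,\qquad |\nabla v|_8\leq CX^{\frac78}Y^{\frac18},\qquad |\nabla v|_\infty+|\nabla^2v|_3\leq CX^{\frac12}Y^{\frac12},\\
|\nabla^2v|_4\leq CX^{\frac14}Y^{\frac34},\qquad |\nabla^2v|_6\leq CY,\\
|\nabla^2u|_4^2\leq C|\nabla u|_\infty Y,\qquad |\nabla\Omega|_4^2\leq CbY .
\end{gather*}
Hence $|N|\leq C|\nabla^2v|_3^3+C|\nabla v|_6|\nabla^2v|_3Y\leq CX^{3/2}Y^{3/2}$.

For $Q$ we have $|Q|\leq C|\nabla^2u|_4^2Y\leq C|\nabla u|_\infty Y^2$. By Lemma \ref{LVlemma}, we also have
\begin{align*}
|Q|&\leq C|\nabla\Omega|_4\,\big|(1+\Theta)^{-\frac12}\nabla^2u\big|_4\,\big|(1+\Theta)^{\frac12}\nabla^3u\big|_2\\
&\leq Cb^{\frac12}Y\Big(Y^2+\int\Theta|\nabla^3u|^2\Big)^{\frac12}\leq\epsilon\int\Theta|\nabla^3u|^2+C_\epsilon(1+b)Y^2 .
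\end{align*}

We turn to $R$, and list its terms according to $(k_1,\dots,k_n)$. For $n\geq5$ they are bounded by constant multiples of
\begin{align*}
(3,1,1,1,1):&\quad Y|\nabla v|_\infty|\nabla v|_6^3\leq CX^{\frac72}Y^{\frac32},\\
(2,2,1,1,1):&\quad |\nabla^2v|_4^2|\nabla v|_6^3\leq CX^{\frac72}Y^{\frac32},\\
(2,1,1,1,1,1):&\quad |\nabla^2v|_6|\nabla v|_6^5\leq CX^5Y,\\
(1,1,1,1,1,1,1):&\quad |\nabla v|_\infty|\nabla v|_6^6\leq CX^{\frac{13}2}Y^{\frac12}.
\end{align*}
Each of these is at most $C(Y^2+X^{14})$.

For $n=4$ the patterns are $(3,2,1,1)$ and $(2,2,2,1)$. They are bounded by
$$
CY|\nabla^2v|_6|\nabla v|_6^2+C|\nabla^2v|_2|\nabla^2v|_6^2|\nabla v|_6\leq CX^2Y^2 .
$$
This proves \eqref{err1}.

For \eqref{err2}, we use that one of the four factors is a derivative of $u$. If this factor is $\nabla u$, the term is at most
$$
C|\nabla u|_\infty\big(Y|\nabla^2v|_3|\nabla v|_6+|\nabla^2v|_3^3\big)\leq C|\nabla u|_\infty X^{\frac32}Y^{\frac32}.
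$$
If it is $\nabla^2u$, the term is at most
$$
C|\nabla^2u|_4\big(Y|\nabla v|_8^2+|\nabla^2v|_4|\nabla^2v|_3|\nabla v|_6\big)\leq C|\nabla u|_\infty^{\frac12}X^{\frac74}Y^{\frac74}.
$$
If it is $\nabla^3u$, one integration by parts turns the term into terms of $\mathcal R$ that contain $\nabla^2u$, and these have just been estimated. Young's inequality now gives \eqref{err2}.
\end{proof}

In the integrations by parts below, a derivative that falls on the coefficient $f(\ell)$ produces an extra factor $G$, and the resulting term belongs to $\mathcal R$. We use this without further comment.

\begin{lemma}[\textbf{Reduction of cubic terms}]\label{reduce}
Let $f=f(\ell)$ be a coefficient as above.
\begin{itemize}
\item[(i)] Each of the following terms is $\approx0$:
$$
\langle\nabla^2\Omega,\nabla^2u,\nabla^2u\rangle,\quad \langle\nabla\Omega,\nabla^2\ell,\nabla^3\ell\rangle,\quad \langle\nabla^2\Omega,\nabla\ell,\nabla^3\ell\rangle,\quad \langle\nabla^2\Omega,\nabla^2\ell,\nabla^2\ell\rangle .
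$$
\item[(ii)] $\int f\,L^2:\Delta S\approx0$.
\item[(iii)] If $v$ is $\ell$ or a component of $u$, then
\begin{align*}
&\int fS_{pq}\big(\partial_p\Delta v\,\partial_q\Delta v-\partial_{pij}v\,\partial_{qij}v\big)\\
&\qquad\approx\int f\big(\partial_{ij}S_{pq}\,\partial_{pi}v\,\partial_{qj}v-\Delta S_{pq}\,\partial_{pi}v\,\partial_{qi}v\big).
\end{align*}
\end{itemize}
\end{lemma}
\begin{proof}
(i) An integration by parts moves one derivative off $\nabla^2\Omega$. This shows that the first term lies in $\mathcal Q+\mathcal R$, and it reduces the fourth term to the second.

The second and third terms are sums of integrals $\int f\phi\psi\,\partial_{ijk}\ell$, where $\phi$ is a component of $\nabla^n\Omega$, $\psi$ is a component of $\nabla^{3-n}\ell$, and $n\in\{1,2\}$. For such an integral put
$$
N=-\int fc^{-2}\phi\,\psi\,\partial_{ij}u_k\in\mathcal N .
$$
We differentiate $N$ by means of $\frac{d}{dt}\int g=\int(D_tg+\theta g)$.

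The term $\theta g$ and the derivative of $fc^{-2}$ contribute to $\mathcal R$. So does $D_t\phi$. Indeed $D_t\Omega$ is a quadratic form in $\nabla u$, so $D_t\phi$ is a sum of products of components of $\nabla^{k_1}u$ and $\nabla^{k_2}u$, with $k_1,k_2\geq1$ and $k_1+k_2=n+2$.

By \eqref{sys}, $D_t\psi$ is a component of $-\nabla^{3-n}\theta$ plus quadratic terms. Likewise, $D_t\partial_{ij}u_k$ is $-c^2\partial_{ijk}\ell$ plus terms with at least two factors. These additional terms contribute to $\mathcal R$ as well. Therefore
$$
\frac{dN}{dt}=\int f\phi\psi\,\partial_{ijk}\ell+\langle\nabla^n\Omega,\nabla^{4-n}u,\nabla^2u\rangle+R,\qquad R\in\mathcal R .
$$
The middle term is in $\mathcal Q$ if $n=1$. If $n=2$, it is of the first type in (i). This proves (i).

(ii) The equation for $L$ in the proof of Lemma \ref{id2} gives
$$
\frac{d}{dt}\int f\tr L^3=-3\int f\,L^2:\nabla^2\theta+R,\qquad R\in\mathcal R,
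$$
so $\int fL^2:\nabla^2\theta\approx0$. Since $\Delta S_{pq}-\partial_{pq}\theta=\frac12(\partial_{pj}\Omega_{jq}+\partial_{qj}\Omega_{jp})$, the claim follows from (i).

(iii) For any two functions $\phi$ and $\psi$,
\begin{align*}
\Delta\phi\,\Delta\psi-\partial_{ij}\phi\,\partial_{ij}\psi&=\partial_j\big(\partial_j\phi\,\Delta\psi-\partial_i\phi\,\partial_{ij}\psi\big),\\
\partial_j\phi\,\Delta\psi-\partial_i\phi\,\partial_{ij}\psi&=\partial_i(\partial_j\phi\,\partial_i\psi)-\partial_j(\partial_i\phi\,\partial_i\psi).
\end{align*}
Take $\phi=\partial_pv$ and $\psi=\partial_qv$, multiply by $fS_{pq}$, and integrate by parts twice.
\end{proof}

We can now differentiate the third order energy
$$
E_3=\frac12\int w\big(|\nabla^3u|^2+c^2|\nabla^3\ell|^2\big).
$$

\begin{lemma}[\textbf{Third order identity}]\label{id3}
We have
\begin{equation}\label{E3}
\frac{dE_3}{dt}\approx-\int w\,S:\big(\Gamma_3+c^2\Sigma_3\big),
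\end{equation}
where
\begin{align*}
(\Gamma_3)_{pq}&=\tfrac{3\kappa}{2}|\nabla^3u|^2\delta_{pq}+2\,\partial_{pij}u\cdot\partial_{qij}u+\partial_p\Delta u\cdot\partial_q\Delta u+\partial_{ijk}u_p\,\partial_{ijk}u_q,\\
(\Sigma_3)_{pq}&=2\kappa|\nabla^3\ell|^2\delta_{pq}+3(1-\kappa)\,\partial_{pij}\ell\,\partial_{qij}\ell+3\kappa\,\partial_p\Delta\ell\,\partial_q\Delta\ell .
\end{align*}
If \eqref{poly} holds, then $\Gamma_3\geq\frac{3\kappa}{2}|\nabla^3u|^2\I$ and $\Sigma_3\geq0$.
\end{lemma}
\begin{proof}
For a scalar function $v$, Leibniz's rule gives
\begin{align*}
\partial_{ijk}v\,D_t\partial_{ijk}v={}&\partial_{ijk}v\,\partial_{ijk}D_tv-3S_{pq}\,\partial_{pij}v\,\partial_{qij}v\\
&-3\,\partial_{ijk}v\,\partial_{ij}u_l\,\partial_{kl}v-\partial_{ijk}v\,\partial_{ijk}u_l\,\partial_lv .
\end{align*}
We apply this to $\ell$ and to the components of $u$, and obtain
\begin{equation}\label{E3raw}
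\begin{split}
\frac{dE_3}{dt}=&-\int w\Big[\frac{3\kappa}{2}\theta|\nabla^3u|^2+S_{pq}\big(3\,\partial_{pij}u\cdot\partial_{qij}u+\partial_{ijk}u_p\,\partial_{ijk}u_q\big)\Big]\\
&-\int wc^2\big[2\kappa\theta|\nabla^3\ell|^2+3S_{pq}\,\partial_{pij}\ell\,\partial_{qij}\ell\big]-3I_1-3I_2+I_3,
\end{split}
\end{equation}
with
\begin{gather*}
I_1=\int w\,\partial_{ijk}u_n\,\partial_{ij}u_l\,\partial_{kl}u_n,\qquad I_2=\int wc^2\,\partial_{ijk}\ell\,\partial_{ij}u_l\,L_{kl},\\
I_3=-\int w\,\partial_{ijk}u_n\,\partial_{ijkn}h-\int wc^2\,\partial_{ijk}\ell\,\big(\partial_{ijk}\theta+G_n\partial_{ijk}u_n\big).
\end{gather*}

\underline{Step 1}: The term $I_1$. In a term $\langle\nabla^3u,\nabla^2u,\nabla^2u\rangle$ we may exchange the component index of any factor with one of its derivative indices. Indeed, the difference is in $\mathcal Q$ or is of the first type in Lemma \ref{reduce}(i). So, modulo $\approx$, all three factors can be treated as totally symmetric tensors. It follows that
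\begin{align*}
\int w\,\partial_{ij}S_{pq}\,\partial_{pi}u_n\,\partial_{qj}u_n&\approx I_1,\\
\int w\,\Delta S_{pq}\,\partial_{pi}u_n\,\partial_{qi}u_n&\approx-2\int w\,\partial_jS_{pq}\,\partial_{pij}u_n\,\partial_{qi}u_n\approx-2I_1 .
\end{align*}
By Lemma \ref{reduce}(iii),
\begin{equation}\label{I1}
3I_1\approx\int wS_{pq}\big(\partial_p\Delta u\cdot\partial_q\Delta u-\partial_{pij}u\cdot\partial_{qij}u\big).
\end{equation}

\underline{Step 2}: The term $I_2$. We write $\partial_{ij}u_l=\partial_iS_{jl}+\frac12\partial_i\Omega_{jl}$. By Lemma \ref{reduce}(i) and (ii),
\begin{equation}\label{I2}
I_2\approx\frac12\int wc^2\,\partial_i(L^2):\partial_iS\approx-\frac12\int wc^2\,L^2:\Delta S\approx0 .
\end{equation}

\underline{Step 3}: The term $I_3$. After an integration by parts in $x_n$, the first term of $I_3$ becomes $\int w\,\partial_{ijk}h\,(\partial_{ijk}\theta+mG_n\partial_{ijk}u_n)$. Here
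$$
\partial_{ijk}h=c^2\big[\partial_{ijk}\ell+\kappa(G_iL_{jk}+G_jL_{ik}+G_kL_{ij})+(\kappa^2+\kappa')G_iG_jG_k\big].
$$
The terms $\partial_{ijk}\ell\,\partial_{ijk}\theta$ cancel. The term containing $G_iG_jG_k\partial_{ijk}\theta$ lies in $\mathcal R$ after one integration by parts, and the other terms with four or more factors lie in $\mathcal R$ already. Hence
$$
I_3\approx3\int\kappa wc^2\big(\partial_{ijk}\ell\,G_n\,\partial_{ijk}u_n+G_iL_{jk}\,\partial_{ijkn}u_n\big).
$$
We integrate the last term by parts in $x_n$, and get
$$
I_3\approx3\int\kappa wc^2\big(G_n\,\partial_{ijk}\ell\,\partial_{jk}\Omega_{in}-L_{in}L_{jk}\,\partial_{ijk}u_n\big).
$$
The first part is $\approx0$ by Lemma \ref{reduce}(i). In the second part, $L_{in}L_{jk}\partial_{ijk}u_n=\partial_{ij}S_{pq}L_{pi}L_{qj}$. So Lemma \ref{reduce}(ii) and (iii) give
\begin{equation}\label{I3}
I_3\approx-3\int\kappa wc^2S_{pq}\big(\partial_p\Delta\ell\,\partial_q\Delta\ell-\partial_{pij}\ell\,\partial_{qij}\ell\big).
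\end{equation}
Inserting \eqref{I1}--\eqref{I3} in \eqref{E3raw} yields \eqref{E3}.

Finally, the last three terms of $\Gamma_3$ are Gram matrices. The matrix $\Sigma_3$ is the sum of the Gram matrix $3\,\partial_{pij}\ell\,\partial_{qij}\ell$ and $\kappa$ times the matrix of Lemma \ref{algebra}(iii) with $W=\nabla^3\ell$. This proves the two lower bounds.
\end{proof}

\begin{lemma}[\textbf{Higher order estimate}]\label{H3}
For $0\leq t\leq T$,
\begin{equation}\label{Ytwo}
Y(t)\leq Ce^{C\Lambda_2(t)}.
\end{equation}
If \eqref{poly} holds, then also
\begin{equation}\label{Yone}
Y(t)\leq\exp\big(Ce^{C\Lambda_1(t)}\big).
\end{equation}
\end{lemma}
\begin{proof}
By Lemma \ref{id3}, there are $N\in\mathcal N$, $Q\in\mathcal Q$ and $R\in\mathcal R$ such that $F=E_3-N$ satisfies
\begin{equation}\label{F3}
\frac{dF}{dt}+\int w\,S:(\Gamma_3+c^2\Sigma_3)=Q+R .
\end{equation}
Lemma \ref{errors} gives $|N|\leq\epsilon Y^2+C_\epsilon X^6$, so that
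\begin{equation}\label{F4}
Y^2\leq CF+CX^6,\qquad F(0)\leq C .
\end{equation}

From \eqref{F3} and \eqref{err2} we get $\frac{dF}{dt}\leq C(1+|\nabla u|_\infty)(Y^2+X^{14})$. With \eqref{F4} and Lemma \ref{H2}, this gives
$$
Y^2(t)\leq Ce^{C\Lambda_2(t)}+C\int_0^t(1+|\nabla u|_\infty)Y^2\dd\tau .
$$
Gronwall's inequality yields \eqref{Ytwo}.

Now assume \eqref{poly}. By \eqref{onesided} and the lower bounds in Lemma \ref{id3},
$$
\int w\,S:(\Gamma_3+c^2\Sigma_3)\geq\frac{3\kappa}{2}\int w\,\Theta|\nabla^3u|^2-CaY^2 .
$$
The first term on the right absorbs the first term in \eqref{err1} when $\epsilon$ is small. Hence $\frac{dF}{dt}\leq C(a+b+X^2)Y^2+CX^{14}$. By \eqref{F4} and Lemma \ref{H2},
$$
Y^2(t)\leq Ce^{C\Lambda_1(t)}+C\int_0^t(a+b+X^2)Y^2\dd\tau .
$$
Since $t\leq\Lambda_1(t)$, Lemma \ref{H2} also gives $\int_0^t(a+b+X^2)\dd\tau\leq Ce^{C\Lambda_1(t)}$. Gronwall's inequality yields \eqref{Yone}.
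\end{proof}

\section{Blow-up criteria for classical solutions}

Let $(\rho,u)$ be the solution given by Theorem \ref{local}, with $\overline T<\infty$. We first check that the extra smoothness assumed in \eqref{standing} is harmless.

Fix $T<\overline T$, and suppose that $K^{-1}\leq\rho\leq K$ on $[0,T]$. We mollify the data. By Theorem \ref{local}, the corresponding solutions eventually exist on $[0,T]$ and converge to $(\rho,u)$ in $C([0,T];H^3)$. They take values in $H^\infty$, because the continuation principle does not depend on $s$. So they satisfy \eqref{standing} with $2K$ in place of $K$. Since $H^3\subset W^{1,\infty}$, the quantities $a$, $b$, $|\nabla u|_\infty$ and $Y$ converge uniformly on $[0,T]$. Therefore \eqref{rhoomega}, \eqref{low}, \eqref{Ytwo} and, under \eqref{poly}, \eqref{Yone} hold for $(\rho,u)$. The constants depend on $K$ but not on $T$.

\subsection{Proof of Theorem \ref{main1}}\ \\

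Suppose that both alternatives in \eqref{crit1} fail. By \eqref{rhoomega}, $\rho$ and $b$ are bounded on $[0,\overline T)$. Hence $K^{-1}\leq\rho\leq K$ on $[0,\overline T)$ for a single $K$, and $\Lambda_1$ is bounded. By \eqref{Yone}, $Y$ is bounded on $[0,\overline T)$, and so is
$$
|\nabla u|_\infty+|\nabla\rho|_\infty\leq CY .
$$
This contradicts Theorem \ref{local}.\qed

\subsection{Proof of Theorem \ref{main2}}\ \\

If $\int_0^{\overline T}|\dv u|_\infty\dd t<\infty$, then $\ell$ is bounded by \eqref{sys}. Also $\|\dv u\|_{BMO}\leq2|\dv u|_\infty$. So it is enough to prove the second assertion.

Suppose that $K^{-1}\leq\rho\leq K$ on $[0,\overline T)$, and that
$$
g=\|\dv u\|_{BMO}+\|\omega\|_{BMO}\in L^1(0,\overline T).
$$
By \eqref{Ytwo}, $\log(e+\|u\|_3)\leq C(1+\Lambda_2)$. Lemma \ref{loglemma} then gives
$$
\frac{d\Lambda_2}{dt}=1+|\nabla u|_\infty\leq C(1+g)(1+\Lambda_2).
$$
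So $\Lambda_2$ is bounded on $[0,\overline T)$. By \eqref{Ytwo} again, $Y$ is bounded, which contradicts Theorem \ref{local}.\qed

\subsection{Proof of Corollary \ref{cor}}\ \\

If $\int_0^{\overline T}|D(u)|_\infty\dd t<\infty$, then $|\dv u|_\infty$ is integrable, and $\omega$ is bounded by \eqref{rhoomega}. This contradicts \eqref{crit2}.

Now suppose that \eqref{crit3} fails. Then $\rho$ and $\rho^{-1}$ are bounded. By \eqref{crit2}, we reach a contradiction once we show that $\omega$ is bounded. In case (i) this follows from $D_t(\omega/\rho)=0$. In case (ii), $\omega\equiv0$ by \eqref{rhoomega}.

In case (iii) the symmetry is preserved, by uniqueness. Let $\sigma$ be the distance to the axis. The vorticity has only an azimuthal component $\omega^\varphi$, and
$$
D_t\Big(\frac{\omega^\varphi}{\rho\sigma}\Big)=0 .
$$
Since $s\geq4$, the initial vorticity is bounded and Lipschitz. It vanishes on the axis, so its size is at most $C\min\{1,\sigma\}$. Along a particle path $\sigma(t)\leq\sigma(0)+\int_0^t|u|_\infty\dd\tau$. Hence
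$$
b(t)\leq C+C\int_0^t|u|_\infty\dd\tau .
$$
The interior estimate for the div--curl system on unit balls gives
$$
|u|_\infty\leq C\big(|u|_2+|\dv u|_\infty+b\big),
$$
and $|u|_2\leq C$ by \eqref{low}. By Gronwall's inequality, $b$ is bounded on $[0,\overline T)$.\qed

\end{document}
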